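\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathcal E}
\title[Renormalized volume and minimal areas]{Renormalized volume, minimal areas and the symmetries of conformally compact Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the renormalized volume of a conformally compact Einstein manifold from below by renormalized areas in codimension two. If the conformal infinity is a product of round spheres and a flat torus, the bound involves areas alone, and it is attained exactly by the fillings that inherit all the continuous symmetries of the boundary. It follows from an inequality attached to any hypersurface-orthogonal Killing field of the boundary, whose equality case decides whether the field extends as such. The results hold in all dimensions $n+1\ge4$, and the inequalities hold for every topology of the filling.
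\end{abstract}

\maketitle

\section{Introduction}

The renormalized volume $V$ of a conformally compact Einstein manifold $(X^{n+1},g)$ is a global quantity, and one would like to express it through the geometry of $X$. When $n$ is odd this is done by Chern--Gauss--Bonnet formulas, due to Epstein [E] for hyperbolic metrics, to Anderson [A] for $n=3$, and to Chang, Qing and Yang [CQY] in general; see [CKLTY] for explicit versions. For $n=3$ the formula is a sharp upper bound for $V$. In higher dimensions its curvature integrand has no evident sign, and for even $n$ it does not apply.

A second expression comes from black hole thermodynamics. If $g$ has a hypersurface-orthogonal Killing field, then $V$ is determined by the boundary stress tensor and the area of the zero set of the field (Smarr [Sm], Gibbons and Hawking [GH]). This presupposes a symmetry of the interior, while only the symmetry of the boundary is given. Delay [D] has recently shown that boundary Killing fields need not extend, even if $\pi_1(X,\partial X)=0$. In his examples the rotations of a round $S^2$ factor are broken.

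In this paper we show that the second expression survives, as an inequality, when the interior has no symmetry. Let $\xi$ be a hypersurface-orthogonal Killing field of the boundary, possibly with zeros. In section 1 we attach to it a boundary energy $\E(\xi)$ and a least renormalized area $A(\xi)$, in the sense of Graham and Witten [GW], of codimension two submanifolds spanning its zero set. Section 2 treats the symmetric case. In section 3 we prove
\begin{equation}\label{main}
nV+\E(\xi)+2\pi A(\xi)\ge0 .
\end{equation}
In section 4 we show that, if $\pi_1(X,\partial X)=0$, equality holds exactly when $\xi$ extends to a hypersurface-orthogonal Killing field of $X$. The known criterion for extension [Bi], [CD] is the pointwise invariance of the stress tensor; here it is the vanishing of a single nonnegative number. In section 5 we average \eqref{main} over the symmetries of a product of round spheres and a flat torus. The energies cancel, and we are left with
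\begin{equation}\label{main2}
V\ge-\frac{2\pi}{n}\,\bar A ,
\end{equation}
where $\bar A$ is the mean of the least areas. The fillings with equality are those with full symmetry. For $S^1\times S^{n-1}$ they are the metrics of Hawking and Page [HP].

The areas in question are those of the Ryu--Takayanagi formula [RT], and a heuristic derivation of an area term without circle symmetry was given by Lewkowycz and Maldacena [LM]. The idea of integrating a Bochner formula for a circle-valued map is taken from Stern [S] and Bray and Stern [BS]. They use harmonic maps on three-manifolds, whereas we use minimal graphs, which make the formula sharp for the Ricci curvature in every dimension. We do not settle whether a given boundary has a filling, or which filling has least renormalized volume, since $A(\xi)$ depends on the filling.

\section{Renormalized volumes and renormalized areas}

Throughout, $n\ge3$, and $\bar X$ is a compact connected manifold of dimension $n+1$ with boundary $M$ and interior $X$. The metric $g$ on $X$ is conformally compact with $\Ric=-ng$, and $\hat g$ is a smooth metric in its conformal infinity. On a collar,
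\[
g=x^{-2}(dx^2+g_x),\qquad g_0=\hat g .
\]
By [CDLS] we may take $g_x$ to be polyhomogeneous, and by [FG], [G],
\begin{equation}\label{exp}
g_x=g_x^\circ+x^nT+O(x^{n+1/2}),\qquad \tr_{\hat g}T=0 .
\end{equation}
Here $g^\circ_x=\hat g+O(x^2)$ collects the terms of order at most $n$ that are locally determined by $\hat g$. These are even powers of $x$ and, for even $n$, a trace-free multiple of $x^n\log x$. The estimate \eqref{exp} can be differentiated by $x\partial_x$ and along $M$. The Einstein equation does not involve $T$ at order $x^n$, so the metric $g^\circ=x^{-2}(dx^2+g_x^\circ)$ satisfies
\begin{equation}\label{ric0}
|\Ric_{g^\circ}+ng^\circ|=O(x^{n+1/2}).
\end{equation}
Tensors on $M$ are extended to the collar independently of $x$. The second fundamental form of the level sets of $x$, for the outer normal $-x\partial_x$, is
\[
L=x^{-2}g_x-\tfrac1{2x}\,\partial_xg_x ,
\]
and $H$ is its trace. For a function $b$ on $M$, and with $\bar g=x^2g$, the conformal change of the Hessian gives
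\begin{equation}\label{hess}
\nabla^2(b/x)=(b/x)\,g+x^{-1}\bar\nabla^2b-\tfrac12\,b\,x^{-2}\partial_xg_x .
\end{equation}
The last two terms have $g$-norm at most $Cx\|b\|_{C^2}$.

We write f.p.\ for the constant term of an expansion in negative powers of $\delta$ and $\log\delta$ as $\delta\to0$. The renormalized volume is
\[
V=\text{f.p.}\,\Vol\{x>\delta\}.
\]

A Killing field $\xi$ is \emph{static} if $\xi^\flat\wedge d\xi^\flat=0$ and $\xi$ does not vanish identically on any component. Let $\xi$ be a static Killing field of $\hat g$, and put $N=|\xi|_{\hat g}$. At a zero, $\nabla\xi$ has rank two. So the zero set $\Lambda$ is empty or a closed submanifold of codimension two, along which $N^2$ vanishes nondegenerately. The form $\alpha=\xi^\flat/N^2$ is closed on $M\setminus\Lambda$. Locally $\alpha=d\tau$, $\xi=\partial_\tau$ and $\hat g=N^2d\tau^2+h$, with $N$ and $h$ independent of $\tau$. Since $g^\circ_x$ is invariant under the local isometries $\tau\mapsto c\pm\tau$, the field $\xi$ is also a static Killing field of $g^\circ$.

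We call the hypersurfaces $\{\tau=\text{const}\}$ of the collar the \emph{pages}. Let $e$ be their $g$-unit normal, which is tangent to the level sets of $x$. We set
\[
\E(\xi)=-\,\text{f.p.}\int_{\{x=\delta\}}L(e,e)\,dA .
\]
Comparing with $g^\circ$ by \eqref{exp}, we find
\begin{equation}\label{LT}
L(e,e)\,dA=L^\circ(e^\circ,e^\circ)\,dA^\circ-\Big(\frac n2\,T\Big(\frac\xi N,\frac\xi N\Big)+O(\delta^{1/2})\Big)dv_{\hat g}.
\end{equation}
For odd $n$ the first term has no constant part, so $\E(\xi)=\frac n2\int_MT(\xi/N,\xi/N)\,dv_{\hat g}$.

A compact smooth submanifold $\Sigma\subset\bar X$ of codimension two, with $\partial\Sigma=\Lambda$, is \emph{admissible} if
\begin{enumerate}
\item $\Sigma=\Lambda\times[0,x_1)$ near $M$, and
\item some closed $1$-form on $\bar X\setminus\Sigma$ agrees with $\alpha$ near $M$.
\end{enumerate}
It may be disconnected, or empty. We put
\[
A(\Sigma)=\text{f.p.}\,\Area(\Sigma\cap\{x>\delta\}),\qquad A(\xi)=\inf_\Sigma A(\Sigma),
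\]
with $A(\xi)=+\infty$ if nothing is admissible. For example, let $\xi$ rotate the $(y_1,y_2)$-plane of a round sphere factor of $M$. Then the zero set of a generic extension of $y_1+iy_2$ to $\bar X$, independent of $x$ near $M$, is admissible. The same construction applies to a circle factor.

We say that $\xi$ \emph{extends} if some Killing field of $g$ agrees with $\xi$ on the collar. We will use two known results.

\begin{theorem}[{[WY], [CG]}]\label{WY}
If $\hat g$ has positive or identically zero scalar curvature, then $M$ is connected and $\pi_1(M)\to\pi_1(X)$ is onto.
\end{theorem}

\begin{theorem}[{[A]}]\label{And}
If $n=3$, then, with the norm of the Weyl curvature normalized as in {\rm[CQY]},
\[
\int_X|\mathcal W|^2dv+6V=8\pi^2\chi(X).
\]
\end{theorem}

\section{The symmetric case}

For admissible $\Sigma$ we study
\[
Q_\Sigma(\delta)=n\Vol\{x>\delta\}-\int_{\{x=\delta\}}L(e,e)\,dA+2\pi\Area(\Sigma\cap\{x>\delta\}).
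\]
We begin with the classical identity behind the Smarr formula.

\begin{lemma}\label{smarr}
Let $K$ be a static Killing field of a Riemannian manifold, with zero set $\Sigma$, and let $e=K/|K|$. Let $\Omega$ be a smooth compact domain whose boundary is tangent to $K$ and transverse to $\Sigma$, with second fundamental form $L$. Then
\[
\int_\Omega\Ric(e,e)=-\int_{\partial\Omega}L(e,e)+2\pi\Area(\Sigma\cap\Omega).
\]
\end{lemma}

\begin{proof}
Off $\Sigma$ the metric is locally a warped product $|K|^2d\tau^2+k$, so $\Delta\log|K|=-\Ric(e,e)$. The normal derivative of $\log|K|$ on $\partial\Omega$ is $L(e,e)$. Near $\Sigma$ the function $|K|$ is asymptotic to a multiple of the distance to $\Sigma$. Now remove a thin tube about $\Sigma$ and apply the divergence theorem.
\end{proof}

\begin{lemma}\label{conv}
As $\delta\to0$, we have $Q_\Sigma(\delta)\to nV+\E(\xi)+2\pi A(\Sigma)$.
\end{lemma}

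\begin{proof}
The right side is the finite part of $Q_\Sigma$, so it suffices to show that $Q_\Sigma$ converges. Let $\delta<\delta'$ be small. The difference $Q_\Sigma(\delta)-Q_\Sigma(\delta')$ involves only the shell $\{\delta\le x\le\delta'\}$. If we compute it with $g^\circ$, Lemma \ref{smarr} and \eqref{ric0} give
\[
\int_{\{\delta\le x\le\delta'\}}\big(\Ric_{g^\circ}(e^\circ,e^\circ)+n\big)\,dv^\circ=O(\delta'^{\,1/2}).
\]
Now replace $g^\circ$ by $g$. The volume of the shell changes by $O(\delta'^{\,1/2})$, because $T$ is trace-free. The area of $\Lambda\times[\delta,\delta']$ changes by $O(\delta'^{\,2})$. By \eqref{LT} the two boundary integrals change by the same constant, up to $O(\delta'^{\,1/2})$.
\end{proof}

\begin{proposition}\label{sym}
Suppose $\xi$ extends to a static Killing field $K$ of $g$. Then the zero set $\Sigma$ of $K$ is admissible, and $nV+\E(\xi)+2\pi A(\Sigma)=0$.
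\end{proposition}

\begin{proof}
The form $K^\flat/|K|^2$ is closed. On the collar it annihilates $\partial_x$, so it is independent of $x$ and equals $\alpha$. Hence $\Sigma$ is admissible and $e=K/|K|$. Lemma \ref{smarr} gives $Q_\Sigma(\delta)=0$.
\end{proof}

\section{The inequality without symmetry}

We replace the missing Killing field by the normal field of a minimal graph. Fix an admissible $\Sigma$, with a closed form $\beta_0$ extending $\alpha$. Take $\delta$ so small that on $\{x\le3\delta\}$ the set $\Sigma$ is a product, $\beta_0=\alpha$, and the eigenvalues of $L$ lie in $[0.9,1.1]$. There we have
\begin{equation}\label{convex}
H-L(v,v)\ge1\qquad\text{whenever }|v|\le1 .
\end{equation}

Using a partition of unity, choose a smooth function $\varrho^2\ge0$ on $\{x\ge\delta\}$ that vanishes exactly and nondegenerately on $\Sigma$ and equals $N^2$ for $x\le2\delta$. For small $\eta>0$ put
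\[
\Omega=\{x\ge\delta,\ \varrho\ge\eta\},\qquad \partial_0=\Omega\cap\{x=\delta\},\qquad \partial_1=\Omega\cap\{\varrho=\eta\}.
\]
The domain $\Omega$ is connected, and its two faces meet at right angles. We write $\mathbf n$ for the outer normal. Let $\kappa$ be the positive part of the largest principal curvature of $\partial_1$, regarded as the boundary of the tube $\{\varrho\le\eta\}$.

We correct $\beta_0$ so that it is tangent to $\partial_1$. Let $\zeta$ be a smooth function equal to $1$ near $0$ and to $0$ on $[1,\infty)$, and set
\[
\beta=\beta_0-d\Big(\zeta\Big(\frac{\varrho-\eta}{\eta}\Big)\,(\varrho-\eta)\,\frac{\langle\beta_0,d\varrho\rangle}{|d\varrho|^2}\Big).
\]
Then $\beta(\mathbf n)=0$ on $\partial_1$. Let $b$ be the pullback of $\beta$ to $\partial_0$.

\begin{lemma}\label{tube}
For small $\delta$ the form $b$ has no zeros. The unit field $E=b^\sharp/|b|$ satisfies
\[
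\int_{\partial_0}|\dv_{\partial_0}E|\le C\delta,
\]
where $C$ depends only on $g$ and $\xi$. As $\eta\to0$,
\[
\int_{\partial_0}L(E,E)\to\int_{\{x=\delta\}}L(e,e),\qquad \int_{\partial_1}\kappa\to2\pi\Area(\Sigma\cap\{x\ge\delta\}).
\]
\end{lemma}

\begin{proof}
We work on $M$ with the norms of $\hat g$. We have $|\alpha|=1/N$ and $|\nabla^j\alpha|\le CN^{-1-j}$. Moreover $\alpha$ and $dN$ are orthogonal for $g^\circ_\delta$, and $g_\delta-g^\circ_\delta=O(\delta^n)$ in $C^3$. Hence
\[
|b-\alpha|+N|\nabla(b-\alpha)|\le C\delta^n/N .
\]
So the $g_\delta$-unit field dual to $b$ differs from $\xi/|\xi|_{g_\delta^\circ}$ by $O(\delta^n)$, and their derivatives differ by $O(\delta^n/N)$. The latter field is divergence-free for $g^\circ_\delta$, and $1/N$ is integrable on $M$. Passing to the metric $\delta^{-2}g_\delta$ multiplies the integral of the divergence by $\delta^{1-n}$. This proves the first assertion.

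The first limit holds because $E=e$ where $N\ge2\eta$. For the second, rescale by $1/\eta$ about a point of $\Sigma$. The tube converges smoothly to the product of $\mathbb R^{n-1}$ with an ellipse, and an ellipse has total curvature $2\pi$.
\end{proof}

For $0<\varepsilon\le1$ and a function $w$ on $\Omega$, put
\[
W=\big(\varepsilon^2+|\beta+dw|^2\big)^{1/2},\qquad \nu=(\beta+dw)^\sharp/W .
\]
Locally $\beta+dw=du$. The equation $\dv\nu=0$ says that the graph $S$ of $u/\varepsilon$ is minimal in $X\times\mathbb R$. In that case $\Delta_S=a^{ij}\nabla_i\nabla_j$, where $a=g^{-1}-\nu\otimes\nu$. The shape operator $B$ of $S$ is $\nabla\nu$, and the Jacobi equation reads
\begin{equation}\label{jac}
\Delta_S\,W^{-1}=\big(n|\nu|^2-|B|^2\big)W^{-1}.
\end{equation}

\begin{lemma}\label{exist}
There is a solution of
\[
\dv\nu=0\ \text{ in }\Omega,\qquad w=0\ \text{ on }\partial_0,\qquad \partial_{\mathbf n}w=0\ \text{ on }\partial_1 .
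\]
It lies in $W^{2,q}(\Omega)$ for all $q<\infty$ and is smooth off $\partial_0\cap\partial_1$. Moreover $\sup|w|$ is bounded independently of $\varepsilon$.
\end{lemma}

\begin{proof}
Replace $\beta$ by $t\beta$, $0\le t\le1$. We derive a priori estimates that are uniform in $t$.

\emph{Height.} We have $\nu\cdot\nabla w\ge W-\varepsilon-|\beta|\ge|\nabla w|-2|\beta|-1$. Testing the equation with $(w-k)_+$, $k\ge0$, gives
\[
\int_\Omega|\nabla(w-k)_+|\le C\,|\{w>k\}| .
\]
By the Sobolev inequality for functions vanishing on $\partial_0$,
\[
(l-k)\,|\{w>l\}|^{n/(n+1)}\le C\,|\{w>k\}|\qquad(l>k).
\]
Stampacchia's iteration bounds $w$ from above, independently of $\varepsilon$. The lower bound is obtained in the same way.

\emph{Gradient on $\partial_0$.} The equation reads $\Delta_Sw=-t\,a^{ij}\nabla_i\beta_j$, so $|\Delta_Sw|\le C$. On $\{\delta\le x\le2\delta\}$ the function $d=\log(x/\delta)$ satisfies $\partial_{\mathbf n}d=0$ on $\partial_1$, and $\Delta_Sd\le-1$ by \eqref{convex}. The maximum principle and the Hopf lemma give $|w|\le Kd$ there, for large $K$.

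\emph{Gradient on $\Omega$.} We use Korevaar's device [K]. On $\partial_1$, differentiating the boundary condition tangentially shows that $|\partial_{\mathbf n}\log W|$ is at most the norm of the second fundamental form. Choose a fixed smooth $\varphi$ with $\partial_{\mathbf n}\varphi$ so negative that
\[
G=\log W+Kw+\varphi
\]
has $\partial_{\mathbf n}G<0$ on $\partial_1$, for every $K$. At an interior maximum of $G$, \eqref{jac} gives
\[
0\ge\Delta_SG\ge-n+|K\nabla_Sw+\nabla_S\varphi|^2-CK-C .
\]
The least eigenvalue of $a$ is $\varepsilon^2/W^2$, so $|\nabla_Sw|\ge\varepsilon/2$ when $W$ is large. For $K$ large in terms of $\varepsilon$, the displayed inequality therefore bounds $W$ at such a maximum. As $W$ is bounded on $\partial_0$, it is bounded on $\Omega$.

Finally, double $\Omega$ across $\partial_1$, using a collar field that is normal on $\partial_1$ and tangent to $\partial_0$. The double has smooth boundary. The metric and $\beta$ extend to it as Lipschitz tensors, since $\beta(\mathbf n)=0$. We obtain a Dirichlet problem, which is uniformly elliptic by the gradient bound. The global $C^{1,\gamma}$ estimate, the $W^{2,q}$ theory and the Leray--Schauder theorem [GT, Chapters 9, 11, 13], applied to even functions, give a solution. Schauder theory gives smoothness off the corner.
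\end{proof}

\begin{lemma}\label{deficit}
With $C$ depending only on $g$ and $\xi$,
\[
\limsup_{\eta\to0}\ \limsup_{\varepsilon\to0}\int_\Omega\Big(|B|^2+n\big(1-|\nu|^2\big)\Big)dv\le Q_\Sigma(\delta)+C\delta .
\]
\end{lemma}

\begin{proof}
Since $\dv\nu=0$, we have the Bochner formula
\[
\dv(\nabla_\nu\nu)=\tr(\nabla\nu\circ\nabla\nu)+\Ric(\nu,\nu)=|B|^2-n|\nu|^2 .
\]
On $\partial_1$ the field $\nu$ is tangent to the boundary, so $\langle\nabla_\nu\nu,\mathbf n\rangle\le\kappa$. On $\partial_0$ write $\nu=\nu^T+\nu_0\mathbf n$. As in Reilly's formula [R], the equation $\dv\nu=0$ eliminates the normal derivative:
\[
-\langle\nabla_\nu\nu,\mathbf n\rangle=L(\nu^T,\nu^T)+H\nu_0^2+\nu_0\dv_{\partial_0}\nu^T-\nu^T(\nu_0).
\]
The Dirichlet condition gives
\[
\nu^T=\cos\vartheta\;Y,\qquad \nu_0=\sin\vartheta,\qquad Y=\frac{b^\sharp}{(\varepsilon^2+|b|^2)^{1/2}},
\]
for some function $\vartheta$ with $|\vartheta|<\pi/2$. Substituting,
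\[
-\langle\nabla_\nu\nu,\mathbf n\rangle=\cos^2\vartheta\,L(Y,Y)+\sin^2\vartheta\,H+\sin\vartheta\cos\vartheta\,\dv_{\partial_0}Y-Y(\vartheta).
\]
By \eqref{convex} the first two terms add up to at least $L(Y,Y)$. The field $Y$ is tangent to the corner, so the last term integrates to $\int\vartheta\dv_{\partial_0}Y$. The divergence theorem now yields
\[
\int_\Omega\big(|B|^2-n|\nu|^2\big)\le-\int_{\partial_0}L(Y,Y)+3\int_{\partial_0}|\dv_{\partial_0}Y|+\int_{\partial_1}\kappa .
\]

To justify these integrations, insert cutoffs $\zeta_k$ that vanish within distance $1/k$ of the corner and have $|\nabla\zeta_k|\le Ck$. The interior error tends to zero because the corner has codimension two and $\nabla\nu\in L^q$ with $q>2$. The boundary error tends to zero because $Y(\zeta_k)$ can be taken bounded.

Now add $n\Vol(\Omega)$ to both sides. As $\varepsilon\to0$ we have $Y\to E$ in $C^1$, and Lemma \ref{tube} completes the proof.
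\end{proof}

The integrand in Lemma \ref{deficit} is nonnegative. Letting $\delta\to0$ and using Lemma \ref{conv}, we obtain the following.

\begin{theorem}\label{ineq}
Let $(X^{n+1},g)$, $n\ge3$, be conformally compact Einstein, and let $\xi$ be a static Killing field of a metric $\hat g$ in its conformal infinity. Then
\[
nV+\E(\xi)+2\pi A(\xi)\ge0 .
\]
\end{theorem}

\section{The case of equality}

In this section we assume $nV+\E(\xi)+2\pi A(\xi)=0$. We do not assume that the infimum $A(\xi)$ is attained. Fix $\theta_0\in M\setminus\Lambda$, and a coordinate ball about it on which $\alpha=d\tau$. We will show that near $\theta_0$ the minimal graphs converge to the pages.

Let $b_0$ be a smooth function on $M$ that equals $r^2-|\theta-\theta_0|^2$ on a smaller ball and is negative elsewhere. Put $f=tb_0/x-1$. By \eqref{hess}, for small $t>0$,
\begin{equation}\label{cvx}
\nabla^2f\ge(f+\tfrac12)\,g\qquad\text{on }\{f\ge0\}.
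\end{equation}
We fix such an $f$. By shrinking $r$ and $t$, we can also find functions of this kind with $\{f\ge0\}$ inside any given neighborhood of $\theta_0$ in $\bar X$.

\begin{lemma}
There are admissible $\Sigma_j$, disjoint from $\{f>1\}$, with $A(\Sigma_j)\to A(\xi)$.
\end{lemma}

\begin{proof}
Let $\psi$ be smooth and nondecreasing, zero on $(-\infty,0]$ and positive elsewhere. By \eqref{cvx}, the flow of $-\psi(f)\nabla f$ does not increase lengths. Since $|\nabla f|\ge f+1$, it moves any compact subset of $X$ into $\{f\le1\}$ in finite time. For admissible $\Sigma$ the set $\Sigma\cap\{f\ge0\}$ is compact. So we may cut the flow off near $M$ without changing its effect on $\Sigma$, and the image of $\Sigma$ is again admissible. Apply this to a minimizing sequence.
\end{proof}

For each $j$ we carry out the construction of section 3. We choose $\delta_j\to0$, then $\eta_j$, then $\varepsilon_j\le\delta_j$, each sufficiently small. By Lemmas \ref{conv} and \ref{deficit} we can arrange that
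\begin{equation}\label{small}
\int_{\Omega_j}\Big(|B_j|^2+n\big(1-|\nu_j|^2\big)\Big)dv\to0,
\end{equation}
and that $\{\varrho_j\le2\eta_j\}$ misses $\{f\ge2\}$. On the contractible set $\{f>2,\ x\ge\delta_j\}$ we write $\beta_j+dw_j=du_j$, with $u_j=\tau$ where $x=\delta_j$.

\begin{lemma}\label{lip}
If the $\varepsilon_j$ are small enough, there is a box $D=O\times(0,x_2)$, with $O$ a ball about $\theta_0$, such that for large $j$
\[
|u_j-\tau|\le Cx,\qquad W_j\le Cx\qquad\text{on }D\cap\{x\ge\delta_j\}.
\]
The box and the constant are independent of $j$.
\end{lemma}

\begin{proof}
We drop the index $j$. For $\theta_1$ near $\theta_0$ put
\[
F=\tau+K\big(|\theta-\theta_1|^2+x-\delta\big),\qquad c_1=\tau(\theta_1).
\]
On $P=\{F<c_1+1,\ x\ge\delta\}$ we have $|\theta-\theta_1|^2+x-\delta\le C/K$. So $P\subset\{f>2\}$ when $K$ is large. The level set $\{F=c\}$ has the form $\{b_c/x=1\}$, where $b_c$ is bounded in $C^2$ independently of $K\ge1$. By \eqref{hess} it is strictly convex as the boundary of $\{F\ge c\}$, once $K$ is large. We fix such a $K$. Then $\dv(\nabla F/|\nabla F|)<0$ on $P$.

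Let $\Gamma:(-\infty,c_1+1)\to\mathbb R$ be smooth and convex, with $\Gamma(s)=s$ for $s\le c_1+\frac12$ and $\Gamma(s)\to\infty$ as $s\to c_1+1$. By Lemma \ref{exist}, $u\le m$ on $P$ for some $m$ independent of $\varepsilon$. On the compact set $\{\Gamma(F)\le m+1\}\cap P$, the function $\Gamma(F)$ is a strict supersolution of the equation for $u$ if $\varepsilon$ is small, uniformly in $\theta_1$. It dominates $u$ on the boundary of that set. Hence $u\le\Gamma(F)$.

There is a similar lower barrier. Evaluating both at $\theta=\theta_1$, we get
\[
|u-\tau|\le K(x-\delta)\qquad\text{for }x-\delta\le1/(2K)\text{ and }\theta\text{ near }\theta_0 .
\]
In particular $W\le C\delta$ where $x=\delta$.

Now take a second function $f_1$ satisfying \eqref{cvx}, with $\{f_1\ge0\}$ inside the region just considered. Since $\tr a\ge n$, we have $\Delta_Sf_1>nf_1$ where $f_1\ge0$. By \eqref{jac}, $\Delta_SW^{-1}\le nW^{-1}$. So $f_1W$ has no positive interior maximum. As $f_1W\le C$ where $x=\delta$, the same bound holds on $\{f_1\ge0,\ x\ge\delta\}$. Finally choose $D$ so that $f_1\ge c/x$ on $D$.
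\end{proof}

After passing to a subsequence, $u_j\to u$ locally uniformly on $D$, where $u$ is locally Lipschitz and $|u-\tau|\le Cx$. Push the measure $W_j\,dv$ forward to $TD$ by $\nu_j$, and let $\mu$ be a weak limit of these measures. By \eqref{small}, $\mu$ is carried by unit vectors. Its projection to $D$ dominates $|\nabla u|\,dv$.

\begin{lemma}\label{ruled}
Let $(p,\nu)$ lie in the support of $\mu$. Then $u$ is constant along every geodesic segment in $D$ that leaves $p$ orthogonally to $\nu$.
\end{lemma}

\begin{proof}
Let $\gamma:[0,\ell]\to D$ be such a segment, with unit initial vector $v$, and let $Z$ be a compact neighborhood of it. The area measure of the graph $S_j$ is $\varepsilon_j^{-1}W_j\,dv$. Let $\lambda_j$ be $\varepsilon_j$ times the Liouville measure on the unit tangent bundle of $S_j$.

Fix a neighborhood of $(p,v)$. The unit tangent vectors of $S_j$ whose projections to $TX$ lie in it have $\lambda_j$-measure bounded below, for large $j$. Follow the geodesic of $S_j$ issuing from each of them, for time $\ell$ or until its projection leaves $Z$. The geodesic flow preserves $\lambda_j$. So the $\lambda_j$-integral of the total curvature of these curves in $X\times\mathbb R$ is at most
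\[
C\ell\int_Z|B_j|\,W_j\,dv ,
\]
which tends to zero by \eqref{small} and Lemma \ref{lip}.

By a diagonal argument, there are geodesics of $S_j$ whose total curvature tends to zero and whose projected initial vectors tend to $(p,v)$. Their projections converge to $\gamma$. Along each of them $u_j/\varepsilon_j$ varies by at most $\ell$, so $u$ is constant on $\gamma$.
\end{proof}

\begin{lemma}\label{pages}
Near $\theta_0$ the pages are totally geodesic.
\end{lemma}

\begin{proof}
We first show that $u=\tau$. Let $\theta\in O$. Since $u$ has boundary values $\tau$, it is not constant near $\theta$. So there are $(p_k,\nu_k)$ in the support of $\mu$ with $p_k\to\theta$. Put
\[
x_k=x(p_k),\qquad c_k=u(p_k),\qquad y=N(\tau-c_k)/x .
\]
On $\{u=c_k\}$ the function $y$ is bounded, uniformly in $k$. The $\hat g$-Hessian of $N(\tau-c_k)$ vanishes on $\{\tau=c_k\}$. Hence \eqref{hess} gives
\[
\nabla^2y=y\,g+O(x^2)\qquad\text{on }\{u=c_k\}.
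\]

Let $v\perp\nu_k$ be a unit vector with $|d\log x(v)|\le\frac12$, and let $\gamma$ be the complete geodesic tangent to $v$. Along $\gamma$ the function $d=\log x$ satisfies $d''=-(1-d'^2)(1+O(x^2))$. So $\gamma$ stays within $\bar g$-distance $Cx_k$ of $p_k$, and lies in $D$ for large $k$. By Lemma \ref{ruled} it lies in $\{u=c_k\}$. Thus $y\circ\gamma$ is a bounded solution on $\mathbb R$ of $y''-y=O(x_k^2)$, and therefore
\[
|y(p_k)|+|dy(v)|\le Cx_k^2 .
\]
These vectors $v$ span $\nu_k^\perp$, with uniform constants. At $p_k$ we have $dy=(N/x)\,d\tau+O(|y|)$. It follows that $\nu_k=\pm e+O(x_k^2)$.

Consequently there is a unit vector $v_k\perp\nu_k$ with $v_k=x\partial_x+O(x_k^2)$. The sectional curvatures are $-1+O(x^2)$, so Jacobi fields grow by a factor at most $C/x_k$ between the heights $x_k$ and $x_2$. Up to the height $x_2/2$, the geodesic tangent to $v_k$ therefore stays within distance $Cx_k$ of the radial geodesic through $p_k$. On it $u=c_k$, and $c_k\to\tau(\theta)$. Hence $u=\tau(\theta)$ on $\{\theta\}\times(0,x_2/2)$.

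So $u=\tau$ on $O\times(0,x_2/2)$, and the support of $\mu$ projects onto this set. Lemma \ref{ruled} now shows that $\nu=\pm e$ on the support, and that geodesics tangent to a page stay in that page.
\end{proof}

\begin{theorem}\label{rigid}
In Theorem \ref{ineq}, suppose that $M$ is connected and $\pi_1(M)\to\pi_1(X)$ is onto. Then equality holds if and only if $\xi$ extends to a static Killing field of $g$. In that case the zero set of the extension attains $A(\xi)$.
\end{theorem}

\begin{proof}
If $\xi$ so extends, the assertions follow from Proposition \ref{sym} and Theorem \ref{ineq}.

Suppose that equality holds, and work near $\theta_0\in M\setminus\Lambda$. The pages are totally geodesic and tangent to $\partial_x$. So $L(e,\cdot)$ vanishes on the vectors tangent to both a page and a level set of $x$. This means that $e$ is an eigenvector of $g_x^{-1}\partial_xg_x$. The direction of $g_x^{-1}d\tau$ is therefore independent of $x$, and it is that of $\xi$. Hence $g=\rho^2d\tau^2+k$, where $k$ is a metric on the pages, and $\partial_\tau k=0$ by Lemma \ref{pages}.

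The Einstein equation along the pages reads $\nabla_k^2\rho=(\Ric_k+nk)\rho$. Along a radial geodesic, with $s=-\log x$, it becomes an equation $\rho_{ss}=q(s)\rho$ in which $q$ does not depend on $\tau$. Let $\rho_1,\rho_2$ be the solutions belonging to two values of $\tau$. By \eqref{exp} both equal $|\xi|_{g^\circ}+O(x^{n-1})$, with the same estimate for the $s$-derivative. Their Wronskian is constant and $O(x^{n-2})$, so it vanishes. Thus $\rho_1=\rho_2$, and $\xi$ is a static Killing field of $g$ near $\theta_0$.

This holds on a connected neighborhood $\mathcal U$ of $M\setminus\Lambda$. Since $\Lambda$ has codimension two, $\pi_1(\mathcal U)\to\pi_1(X)$ is onto. So the preimage of $\mathcal U$ in the universal cover is connected. Einstein metrics are real analytic [DK]. By Nomizu's theorem [N], the lift of $\xi$ extends to a Killing field of the universal cover. The extension is invariant under deck transformations and is static, because both properties hold on an open set. Let $K$ be the resulting field on $X$. Along radial geodesics $K$ and $\xi$ are Jacobi fields, and they agree for small $x$ off $\Lambda$. So they agree on the collar.
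\end{proof}

For instance, the inequality is strict for each broken rotation of the $S^2$ factor in the examples of [D].

\section{Products of spheres and tori}

Let $(M,\hat g)$ be a Riemannian product
\[
M=T^{k_0}\times S^{k_1}\times\dots\times S^{k_p},\qquad k_0\ge0,\quad p\ge0,\quad k_i\ge2\ \ (i\ge1),
\]
of a flat torus and round spheres of any radii. Let $\xi_1,\dots,\xi_{k_0}$ be a parallel orthonormal frame of the torus. These fields are static, and so is the generator of the rotations in any $2$-plane of $\mathbb R^{k_i+1}\supset S^{k_i}$.

On these rotations $A$ is finite, by section 1 and Theorem \ref{ineq}. It is also upper semicontinuous. Indeed, an admissible $\Sigma$ can be moved by diffeomorphisms that are rotations near $M$, and its renormalized area then varies continuously, because $g^\circ$ is invariant. Let $A_i$ be the mean of $A$ over the $2$-planes of the $i$-th sphere, and put
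\[
\bar A=\frac1n\Big(\sum_{j=1}^{k_0}A(\xi_j)+\sum_{i=1}^pk_iA_i\Big).
\]
Define $\bar\E$ in the same way.

\begin{lemma}
$\bar\E=0$.
\end{lemma}

\begin{proof}
At each point of $M$, the corresponding mean of $\xi\otimes\xi/N^2$ is $\hat g^{-1}/n$. So the terms involving $T$ in \eqref{LT} have mean zero. The metric $g_x^\circ$ is a multiple of $\hat g$ on each factor, so the mean of $L^\circ(e^\circ,e^\circ)$ is $H^\circ/n$. Finally,
\[
\int_{\{x=\delta\}}H^\circ dA^\circ=-\delta\frac{d}{d\delta}\Area^\circ\{x=\delta\}.
\]
A constant term on the right could only come from a term $\log\delta$ in the area. There is none, since the logarithmic coefficient of $g_x^\circ$ is trace-free.
\end{proof}

\begin{theorem}\label{prod}
Let $(X^{n+1},g)$, $n\ge3$, be any conformally compact Einstein manifold whose conformal infinity is represented by such a product. Then, for every frame $\xi_j$,
\[
V\ge-\frac{2\pi}{n}\,\bar A .
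\]
Equality holds for some frame if and only if every Killing field of $\hat g$ extends to $X$.
\end{theorem}

\begin{proof}
The inequality is the mean of the inequalities of Theorem \ref{ineq}. If equality holds, then it holds in Theorem \ref{ineq} for each $\xi_j$ and for almost every rotation. These fields span the Killing algebra of $\hat g$, and they extend by Theorems \ref{WY} and \ref{rigid}.

Conversely, suppose that every Killing field extends. Invariance gives
\[
g_x=\gamma_x+\sum_ib_i(x)^2g_{S^{k_i}},
\]
where $\gamma_x$ is a translation-invariant metric on the torus. So the rotations are static for $g$ on the collar, and hence on $X$ by analyticity. Let $J$ be the volume density of the level sets of $x$. The Einstein equation in the torus directions says that the trace-free part of $J\gamma_x^{-1}\,x\partial_x\gamma_x$ is a constant matrix. This matrix is symmetric for each $\gamma_x$, and so for $\gamma_0$. In an orthonormal frame of its eigenvectors, $\gamma_x$ is diagonal for all $x$. The fields of this frame are then static as well, and Theorem \ref{rigid} gives equality.
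\end{proof}

On $S^1\times S^{n-1}$, Birkhoff's theorem identifies the fully symmetric fillings as the hyperbolic metric on $S^1\times B^n$ and the Riemannian Schwarzschild--anti-de Sitter metrics. Write $A_0=A(\xi_1)$.

\begin{corollary}
Every conformally compact Einstein filling of the product $S^1\times S^{n-1}$ satisfies
\[
n^2V+2\pi\big(A_0+(n-1)A_1\big)\ge0 .
\]
Equality holds exactly for the hyperbolic and the Schwarzschild--anti-de Sitter fillings.
\end{corollary}

As a check, take $n=3$ and a black hole of radius $r$. The circle has length $\ell=4\pi r/(1+3r^2)$, and
\[
V=\tfrac{2\pi}3\ell\,(r-r^3),\qquad A_0=4\pi r^2,\qquad A_1=-2\ell r .
\]
These values give equality.

In dimension four, the lower bounds for $V$ combine with Theorem \ref{And} to bound the Weyl energy from above.

\begin{corollary}\label{four}
Let $n=3$. For every static Killing field $\xi$ of $\hat g$,
\[
\int_X|\mathcal W|^2dv\le8\pi^2\chi(X)+2\E(\xi)+4\pi A(\xi).
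\]
If $\hat g$ is a flat torus, a round sphere or a product $S^1\times S^2$, then
\[
\int_X|\mathcal W|^2dv\le8\pi^2\chi(X)+4\pi\bar A .
\]
\end{corollary}

We close with the thermodynamic meaning of Theorem \ref{ineq}. Let $n$ be odd, let $M$ be the product of a circle of length $\ell$ with an arbitrary closed Riemannian manifold, and let $\xi$ be the unit field along the circle. With Newton's constant equal to one, the action of a filling is $I=nV/8\pi$, and its energy is $E=-\E(\xi)/(8\pi\ell)$. Theorem \ref{ineq} becomes
\[
\ell E-I\le\tfrac14A(\xi).
\]
So the thermodynamic entropy of every Einstein filling is at most one quarter of the least area. Under the hypotheses of Theorem \ref{rigid}, equality characterizes the static fillings. If $n=3$, $\chi(X)\le0$, and the class of $\xi^\flat$ extends to $X$, then $A(\xi)=0$. Corollary \ref{four} then gives $E\le0$, with equality only if $g$ is hyperbolic. For static fillings, the nonpositivity of the vacuum energy is due to Hickling and Wiseman [HW].

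\begin{thebibliography}{CKLTY}

\bibitem[A]{A} M. Anderson, $L^2$ curvature and volume renormalization of AHE metrics on 4-manifolds, Math. Res. Lett. 8 (2001), 171--188.

\bibitem[Bi]{Bi} O. Biquard, Continuation unique \`a partir de l'infini conforme pour les m\'etriques d'Einstein, Math. Res. Lett. 15 (2008), 1091--1099.

\bibitem[BS]{BS} H. Bray and D. Stern, Scalar curvature and harmonic one-forms on three-manifolds with boundary, arXiv:1911.06803.

\bibitem[CG]{CG} M. Cai and G. Galloway, Boundaries of zero scalar curvature in the AdS/CFT correspondence, Adv. Theor. Math. Phys. 3 (1999), 1769--1783.

\bibitem[CKLTY]{CKLTY} J. Case, A. Khaitan, Y.-J. Lin, A. Tyrrell and W. Yuan, Computing renormalized curvature integrals on Poincar\'e--Einstein manifolds, preprint, 2024.

\bibitem[CQY]{CQY} S.-Y. A. Chang, J. Qing and P. Yang, On the renormalized volumes for conformally compact Einstein manifolds, arXiv preprint, December 2005.

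\bibitem[CD]{CD} P. Chru\'sciel and E. Delay, Unique continuation and extensions of Killing vectors at boundaries for stationary vacuum space-times, J. Geom. Phys. 61 (2011), 1249--1257.

\bibitem[CDLS]{CDLS} P. Chru\'sciel, E. Delay, J. Lee and D. Skinner, Boundary regularity of conformally compact Einstein metrics, J. Differential Geom. 69 (2005), 111--136.

\bibitem[D]{D} E. Delay, Symmetry breaking Poincar\'e--Einstein metrics and non-extendable boundary Killing fields, arXiv:2611.30754.

\bibitem[DK]{DK} D. DeTurck and J. Kazdan, Some regularity theorems in Riemannian geometry, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 249--260.

\bibitem[E]{E} C. Epstein, Appendix to S. Patterson and P. Perry, The divisor of Selberg's zeta function for Kleinian groups, Duke Math. J. 106 (2001), 321--390.

\bibitem[FG]{FG} C. Fefferman and C. R. Graham, \emph{The ambient metric}, Ann. of Math. Studies 178, Princeton, 2012.

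\bibitem[GH]{GH} G. Gibbons and S. Hawking, Classification of gravitational instanton symmetries, Comm. Math. Phys. 66 (1979), 291--310.

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[G]{G} C. R. Graham, Volume and area renormalizations for conformally compact Einstein metrics, Rend. Circ. Mat. Palermo (2) Suppl. 63 (2000), 31--42.

\bibitem[GW]{GW} C. R. Graham and E. Witten, Conformal anomaly of submanifold observables in AdS/CFT correspondence, Nuclear Phys. B 546 (1999), 52--64.

\bibitem[HP]{HP} S. Hawking and D. Page, Thermodynamics of black holes in anti-de Sitter space, Comm. Math. Phys. 87 (1983), 577--588.

\bibitem[HW]{HW} A. Hickling and T. Wiseman, Vacuum energy is non-positive for (2+1)-dimensional holographic CFTs, arXiv:1508.04460.

\bibitem[K]{K} N. Korevaar, An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation, Proc. Sympos. Pure Math. 45, Part 2 (1986), 81--89.

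\bibitem[LM]{LM} A. Lewkowycz and J. Maldacena, Generalized gravitational entropy, J. High Energy Phys. 08 (2013), 090.

\bibitem[N]{N} K. Nomizu, On local and global existence of Killing vector fields, Ann. of Math. 72 (1960), 105--120.

\bibitem[R]{R} R. Reilly, Applications of the Hessian operator in a Riemannian manifold, Indiana Univ. Math. J. 26 (1977), 459--472.

\bibitem[RT]{RT} S. Ryu and T. Takayanagi, Holographic derivation of entanglement entropy from AdS/CFT, Phys. Rev. Lett. 96 (2006), 181602.

\bibitem[Sm]{Sm} L. Smarr, Mass formula for Kerr black holes, Phys. Rev. Lett. 30 (1973), 71--73.

\bibitem[S]{S} D. Stern, Scalar curvature and harmonic maps to $S^1$, arXiv:1908.09754.

\bibitem[WY]{WY} E. Witten and S.-T. Yau, Connectedness of the boundary in the AdS/CFT correspondence, Adv. Theor. Math. Phys. 3 (1999), 1635--1655.

\end{thebibliography}

\end{document}
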